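\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{On Maximal Functions Associated to Families of\\ Polynomial Curves and Surfaces in $\RR^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the sharp range of $L^p$ bounds for maximal averages over graphs of polynomial maps $\RR^k\to\RR^d$, in every dimension, codimension, and degree. If the supremum is taken over the terms of degree less than $s_i$ in the $i$-th coordinate, then the critical exponent is $1+(s_1+\dots+s_d)/k$. Averages over thickened graphs are bounded at this exponent with a logarithmic loss. Averages over the graphs themselves are bounded above it, apart from an explicit class of curves that admits Besicovitch sets. The results in degree one include the Kakeya maximal conjecture and the positivity of the measure of $(n,k)$-Besicovitch sets for $k\geq2$. The proofs use the quaternionic Monge--Amp\`ere equation, an entropy bound for Vandermonde determinants, and velocity averaging.
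\end{abstract}

\section{Introduction}
This paper concerns maximal averages over curves and surfaces in $\RR^n$. The basic example is the Kakeya maximal function, which assigns to each direction the largest average of $|f|$ over a unit tube of radius $\delta$ with that direction. The Kakeya maximal conjecture asserts that its norm on $L^n$ is $O_\eps(\delta^{-\eps})$. C\'ordoba \cite{Cor} proved this for $n=2$. Wang and Zahl \cite{WZ} showed that Kakeya sets in $\RR^3$ have full dimension, and the preprints \cite{OA3,OA4} treat the maximal function in $\RR^3$ and the dimension of Kakeya sets in $\RR^4$. See \cite{HRZ} for partial results in higher dimensions.

One can make the objects bigger, by replacing lines with $k$-planes. For $k\geq2$ the resulting maximal function is expected to be bounded on $L^p$ for $p>n/k$, without any thickening. For progress on this problem and its geometric counterpart, see \cite{Chr,Bo91,Obe,LPSW}.

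One can also make the objects curved. Building on work of Bourgain \cite{Bo86} and Wolff \cite{Wol} on circles, Zahl \cite{Zahl} showed that a supremum over $s$ parameters in a cinematic family of plane curves has critical exponent $s+1$. His model is the family of polynomial graphs, with the supremum taken over the terms of degree less than $s$. He asked for analogues of his Kakeya-type and Bourgain-type theorems in $\RR^n$, and pointed out that the former would contain the Kakeya maximal conjecture. Later work has dealt with further planar families \cite{CCG} and with dilates of a single curve in $\RR^n$ \cite{GOS}.

We prove both analogues for the polynomial model, and we do so for surfaces of every dimension.

\subsection{The Setup}
Fix integers $k,d\geq1$ and $1\leq s_i<m_i$ for $i=1,\dots,d$. Put
\[
n=k+d,\qquad I=[-1,1]^k,\qquad s=s_1+\dots+s_d,\qquad p_c=1+\frac sk.
\]
Consider polynomial maps $\RR^k\to\RR^d$ with all coefficients in $[-1,1]$. Let $\cW$ consist of those maps $w$ with $\deg w_i<s_i$ for each $i$. Let $\cV$ consist of those maps $v$ for which $v_i$ involves only monomials of degrees $s_i,\dots,m_i-1$. We regard $\cV$ as a cube with Lebesgue measure.

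For a function $f(t,y)$, we write $A_\delta f(t,y)$ for the average of $|f(t,\cdot)|$ over the cube with center $y$ and side $2\delta$.

\begin{defn}
For $f\colon\RR^k\times\RR^d\to\CC$ and $v\in\cV$, let
\[
Mf(v)=\sup_{w\in\cW}\Big|\int_I f\big(t,v(t)+w(t)\big)\,dt\Big|,\qquad M_\delta f=M(A_\delta f).
\]
\end{defn}

\begin{example}
If all $s_i=1$ and all $m_i=2$, then $v$ is the direction of a $k$-plane, $w$ is a translation, and $p_c=n/k$. If $k=1$, then $s$ is the number of parameters in the supremum and $p_c=s+1$. If $k=d=1$, we have the model family from \cite{Zahl}.
\end{example}

\subsection{Kakeya-type maximal functions}
\begin{thm}\label{kakeyaThm}
For all $0<\delta<1/2$,
\begin{equation}\label{kakeyaBd}
\|M_\delta f\|_{L^p(\cV)}\leq C(\log 1/\delta)^2\|f\|_{L^p(\RR^n)},\qquad p\geq 1+\frac sk.
\end{equation}
\end{thm}

For smaller $p$ the operator norm grows like a power of $1/\delta$. We have not tried to optimize the power of the logarithm. Results for polynomial curves were known over finite fields \cite{EOT} and over $\mathbb{Q}_p$ \cite{Lou}.

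When the degrees agree and $v$ is homogeneous, we obtain every $L^p\to L^q$ norm up to logarithms.

\begin{thm}\label{pqThm}
Suppose that $s_i=\sigma$ and $m_i=\sigma+1$ for all $i$. Let $1\leq p,q\leq\infty$, and put
\[
D=\binom{k+\sigma-1}{\sigma},\qquad
\alpha=\max\Big\{0,\ \frac k\sigma\Big(\frac{p_c}p-1\Big),\ d\Big(\frac1p-\frac Dq\Big)\Big\}.
\]
Then $\delta^{-\alpha}\lesssim\|M_\delta\|_{L^p\to L^q}\lesssim(\log1/\delta)^2\delta^{-\alpha}$.
\end{thm}

\subsection{Bourgain-type maximal functions}
Call the family \emph{exceptional} if $k=1$ and $m_i=s_i+1$ for some $i$. For every other family, the thickening can be removed.

\begin{thm}\label{bourgainThm}
Let $1\leq p<\infty$. The estimate
\begin{equation}\label{bourgainBd}
\|Mf\|_{L^p(\cV)}\leq C_p\|f\|_{L^p(\RR^n)},\qquad f\in C_c(\RR^n),
\end{equation}
holds if and only if the family is not exceptional and $p>1+s/k$.
\end{thm}

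\begin{rem}
The planar Kakeya-type theorem in \cite{Zahl} permits general smooth families and a general choice of prescribed parameters. Our theorems cover only the polynomial families above. Some restriction is unavoidable when $d\geq2$, as an example going back to Bourgain \cite{Bo91b} shows. The curves $(t,\ v_2+v_1t,\ v_2t+v_1t^2)$ have arbitrary linear coefficient $(v_1,v_2)$, yet all of them lie in the surface $y_2=ty_1$. We do not determine the critical exponent of a general smooth family in $\RR^n$.
\end{rem}

\subsection{Applications to geometric measure theory}
\begin{thm}\label{gmtThm}
Let $E\subset\RR^n$ be Borel. In this statement, allow $v$ and $w$ to have coefficients of any size. Suppose that for every $v$ in a set of positive measure there is a $w$ with
\[
\big|\{t\in\RR^k\colon(t,v(t)+w(t))\in E\}\big|>0.
\]
Then $E$ has Hausdorff dimension $n$. If the family is not exceptional, then $|E|>0$.
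\end{thm}

In degree one, this says that Kakeya sets have full dimension, and that a set containing a $k$-dimensional disc in every direction has positive measure when $k\geq2$. Much less than a disc is needed for the second conclusion: \emph{a Borel set $F\subset\RR^d$, $d\geq2$, that contains an arc of a translate of every parabola has positive measure.} To see this, apply the theorem to $\RR\times F$ with $k=1$, $s_i=1$, and $m_i=3$.

\subsection{Main ideas, and a sketch of the proof}
\noindent\textbf{Lines.} In Dvir's finite field argument \cite{Dvir}, a polynomial that vanishes on much of a line vanishes on all of it. Arsovski \cite{Ars} found a $p$-adic counterpart. Over $\RR$ we replace the polynomial by a plurisubharmonic function $u\leq0$ of $n$ quaternionic variables, using the theory of Alesker \cite{Al1,Al2}.

The reason for using $\HH^n$ is a dimension count. To make $u$ drop by $f$ over distance $\rho$, we prescribe the determinant of its quaternionic Hessian to be $(f/\rho^2)^n$ near $\CC^n\subset\HH^n$. Since $\CC^n$ has real codimension $2n$, the total mass is about $\int f^n$, whatever the value of $\rho$. Moreover, the $\rho$ neighborhood of a disc in $\RR^4$ has Newtonian capacity about $1/\log(1/\rho)$. So the drop in $u$ spreads along each quaternionic line at only a logarithmic cost.

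\medskip
\noindent\textbf{Curves.} A polynomial curve whose coordinates have degrees summing to $N$ is the image of a line in $\RR^{N+1}$ under a fixed polynomial map. The leading coefficients determine some coordinates of the direction of this line, and the others may be chosen freely. Lifting curves to lines was used by Nadjimzadah \cite{Nad}, and for polynomial curves over $\mathbb{Q}_p$ by Lou \cite{Lou}.

\medskip
\noindent\textbf{Surfaces.} Foliating a surface by curves gives only $p\geq1+s$. Instead we regard the surface as a curve in the space of its $(k-1)$-dimensional slices. In the $i$-th coordinate a slice has $D_i=\binom{k+s_i-1}{s_i}$ coefficients, and their degrees in the remaining variable sum to $s_iD_i/k$. Integration over slices improves $L^p$ to $L^{pD_i}$ in these coefficients. A mixed norm estimate for curves then applies when
\begin{equation}\label{numerology}
\frac1p+\sum_{i=1}^d\frac{s_iD_i/k}{pD_i}=1,
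\end{equation}
that is, when $p=p_c$.

\medskip
\noindent\textbf{Removing the thickening.} As in \cite{Bo86,Zahl}, it is enough to prove a power gain at high frequencies for a single exponent. We apply the estimate for curves to the pair $(P,\partial_1P)$, where $P=v+w$. This shows that the tangent lines to the graphs are well distributed. Averages of a high frequency function along well distributed lines are small, by velocity averaging \cite{GLPS}.

\subsection{Paper organization}
Sections \ref{lineSec} and \ref{curveSec} treat lines and curves, and Section \ref{sliceSec} contains the estimate for slices. Theorems \ref{kakeyaThm} and \ref{pqThm} are proved in Section \ref{mainSec}, Theorem \ref{bourgainThm} in Section \ref{bourgainSec}, and Theorem \ref{gmtThm} in Section \ref{gmtSec}. All lower bounds are in Appendix \ref{exampleSec}.

\subsection{Notation}
We write $X\lesssim Y$ if $X\leq CY$, where $C$ depends only on dimensions, degrees, Lebesgue exponents, and fixed bounds on coefficients. Our upper bounds follow from H\"older's inequality when $\delta\gtrsim1$, so we always take $\delta$ small. In a mixed norm $L^{q_1}\cdots L^{q_d}$, the last variable is integrated first. We use the Riesz--Thorin theorem for mixed norms \cite{BP}. It applies to our maximal operators after the supremum is linearized by a measurable choice of parameters.

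\section{Lines and quaternionic potentials}\label{lineSec}
For $x\in\RR^n$, $n\geq2$, define the Nikodym maximal function
\[
\mathcal N_\rho f(x)=\sup_{\ell\ni x}\ \rho^{1-n}\int_{\ell^\rho}|f|,
\]
where $\ell^\rho$ is the $\rho$ neighborhood of the line $\ell$.

\begin{prop}\label{nikodymProp}
If $0<\rho<1/2$ and $f$ is supported in $B(0,1)$, then
\[
\|\mathcal N_\rho f\|_{L^n(B(0,1))}\lesssim(\log1/\rho)^2\|f\|_n.
\]
\end{prop}

\subsection{The quaternionic Monge--Amp\`ere operator}
Let $e_0,e_1,e_2,e_3$ be the quaternions $1,\mathbf i,\mathbf j,\mathbf k$, and write the coordinates of $q\in\HH^n$ as $q_i=\sum_\alpha q_{i\alpha}e_\alpha$. The quaternionic Hessian of a smooth real function $u$ is the matrix
\[
(Hu)_{ij}=\sum_{\alpha,\beta=0}^3 e_\alpha\,\frac{\partial^2u}{\partial q_{i\alpha}\partial q_{j\beta}}\,\bar e_\beta.
\]
It is hyperhermitian: $(Hu)^*=Hu$. We call $u$ \emph{plurisubharmonic} (psh) if $Hu$ is positive semidefinite.

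If $e\in\RR^n$, then the Laplacian of $\xi\mapsto u(q+e\xi)$ on $\HH=\RR^4$ equals $e^*(Hu)e$. Hence a psh function is subharmonic on each such line, and it is also subharmonic on $\RR^{4n}$. By the chain rule,
\begin{equation}\label{chain}
H(\chi\circ u)=\chi'(u)Hu+\chi''(u)\zeta\zeta^*,\qquad \zeta_i=\sum_\alpha e_\alpha\frac{\partial u}{\partial q_{i\alpha}}.
\end{equation}

We write $\det$ for the Moore determinant, a real homogeneous polynomial of degree $n$ on the space of hyperhermitian $n\times n$ matrices. Its symmetric multilinear polarization is denoted $\det(X_1,\dots,X_n)$. We use the following known facts.
\begin{itemize}
\item[(Q1)] On real symmetric matrices, $\det$ is the usual determinant. For $X$ hyperhermitian and any quaternionic $n\times n$ matrix $\Xi$, we have $\det(\Xi X\Xi^*)=\det X\cdot\det(\Xi\Xi^*)$. \cite[Theorem 1.1.9]{Al1}
\item[(Q2)] If $X_1,\dots,X_n\geq0$, then $\det(X_1,\dots,X_n)\geq0$. \cite[Theorem 1.1.15]{Al1}
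\item[(Q3)] Let $u,\varphi$ be smooth and psh on a closed ball. If $\det H\varphi\leq\det Hu$ in the ball and $u\leq\varphi$ on its boundary, then $u\leq\varphi$ in the ball. \cite[Theorem 2.2.1]{Al1}
\item[(Q4)] If $\cB\subset\HH^n$ is a Euclidean ball and $G\in C^\infty(\overline\cB)$ is positive, then there is a psh function $u\in C^\infty(\overline\cB)$ with $\det Hu=G$ and $u|_{\partial\cB}=0$. \cite[Theorem 0.1.4]{Al2}
\end{itemize}

We also need integration by parts. This is known as well, but the proof is short.

\begin{lem}\label{partsLem}
If $g_0\in C_c^\infty(\cB)$ and $g_1,\dots,g_n\in C^\infty(\cB)$, then
\[
\int g_0\det(Hg_1,Hg_2,\dots,Hg_n)=\int g_1\det(Hg_0,Hg_2,\dots,Hg_n).
\]
\end{lem}
\begin{proof}
After multiplying by a cutoff equal to $1$ near the support of $g_0$, we may assume that every $g_j$ has compact support. The operator $H$ has symbol $-\xi\xi^*$, where $\xi\in\HH^n$ is a column vector. So the left side is a constant multiple of
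\[
\int_{\xi_0+\dots+\xi_n=0}\det(\xi_1\xi_1^*,\dots,\xi_n\xi_n^*)\prod_{j=0}^n\hat g_j(\xi_j).
\]
Let $\Xi$ have columns $\xi_1,\dots,\xi_n$. By (Q1), $\det(\sum\lambda_j\xi_j\xi_j^*)=\lambda_1\cdots\lambda_n\det(\Xi\Xi^*)$, so the multiplier equals $\det(\Xi\Xi^*)/n!$. Replacing $\xi_1$ by $\xi_0=-\xi_1-\dots-\xi_n$ replaces $\Xi$ by $\Xi T$, where $T$ is a real matrix of determinant $-1$. By (Q1) with $X=TT^*$, the multiplier does not change.
\end{proof}

The next inequality, and its proof, are the quaternionic version of an estimate of B{\l}ocki \cite{Blo}.

\begin{lem}\label{blockiLem}
Let $u,\psi\in C^\infty(\overline\cB)$ be psh and nonpositive, with $u|_{\partial\cB}=0$. Then
\[
\int_\cB(-u)^n\det H\psi\leq n!\,\|\psi\|_\infty^n\int_\cB\det Hu.
\]
\end{lem}
\begin{proof}
Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\eps]$ and to $1$ on $[2\eps,\infty)$. Put $\chi_j(x)=\int_0^x\chi_{j-1}$. For $j\geq1$ the function $\chi_j$ is convex, so \eqref{chain} gives $H(\chi_j(-u))\geq-\chi_{j-1}(-u)Hu$. Also, $\chi_j(-u)$ has compact support in $\cB$.

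Writing $X[j]$ for $j$ copies of $X$, define
\[
J_j=\int\chi_j(-u)\det\big(H\psi[j],Hu[n-j]\big).
\]
Lemma \ref{partsLem}, (Q2), and the sign of $\psi$ give
\[
J_j=\int\psi\,\det\big(H(\chi_j(-u)),H\psi[j-1],Hu[n-j]\big)\leq\|\psi\|_\infty J_{j-1}.
\]
Thus $J_n\leq\|\psi\|_\infty^n\int\det Hu$. As $\eps\to0$, we have $\chi_n(x)\to x^n/n!$ for $x\geq0$.
\end{proof}

\subsection{Propagation along a quaternionic line}
For $0<\rho<1/2$, let
\[
S=\{\xi\in\RR^4\colon|\xi_0|\leq3,\ |\xi_1|\leq1,\ |(\xi_2,\xi_3)|\leq\rho/2\}\subset B(0,4).
\]
\begin{lem}\label{harnackLem}
If $U\geq0$ is smooth and superharmonic on $\overline{B(0,8)}\subset\RR^4$, then
\[
\rho^{-2}\int_SU\lesssim\log(1/\rho)\,U(0).
\]
\end{lem}
\begin{proof}
Let $\mathcal G$ be the Green function of $B(0,8)$, normalized to have singularity $|\xi-\zeta|^{-2}$. Let $\nu$ be the restriction to $B(0,6)$ of the Riesz measure of $U$. Then
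\[
U=U_0+\int\mathcal G(\cdot,\zeta)\,d\nu(\zeta),
\]
where $U_0\geq0$ is harmonic in $B(0,6)$. By Harnack's inequality, $U_0\lesssim U_0(0)\leq U(0)$ on $S$. Since $\mathcal G(0,\zeta)=|\zeta|^{-2}-8^{-2}\gtrsim1$ for $|\zeta|\leq6$, the mass of $\nu$ is $O(U(0))$.

Finally, $\rho^{-2}|S\cap B(\zeta,r)|\lesssim\min(r^2,r^4\rho^{-2})$. Summing over dyadic $r$ gives, uniformly in $\zeta$,
\[
\rho^{-2}\int_S\mathcal G(\xi,\zeta)\,d\xi\leq\rho^{-2}\int_S|\xi-\zeta|^{-2}\,d\xi\lesssim\log(1/\rho).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{nikodymProp}}
We may assume that $f\geq0$ and $\|f\|_n=1$. Write points of $\HH^n$ as $q=x+\mathbf ia+\mathbf jb+\mathbf kc$ with $x,a,b,c\in\RR^n$, and put $\omega=(b,c)\in\RR^{2n}$. Let $\cB=B(0,20)\subset\HH^n$.

\medskip
\noindent\textbf{Step 1: The potential.} Choose smooth, nonnegative, compactly supported functions $\phi$ on $\RR^n$ and $\chi$ on $\RR^{2n}$, each equal to $1$ on the ball of radius $3$. Put
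\[
F(x)=\rho^{-n}\int_{B(x,2\rho)}f,\qquad F_1=f*\rho^{-n}\phi(\cdot/\rho),\qquad G(q)=1+\rho^{-2n}F_1(x)^n\chi(\omega/\rho).
\]
By Young's inequality, $\int_\cB G\lesssim1$. Let $u$ be given by (Q4). It is subharmonic, so $u\leq0$. We claim that
\begin{equation}\label{drop}
-u(q)\geq F(x)/8\qquad\text{if }|q|\leq10\text{ and }|\omega|\leq\rho.
\end{equation}
Indeed, $G\geq(F(x)/\rho^2)^n$ throughout $B(q,\rho)$. The function
\[
\varphi(q')=\frac{F(x)}{8\rho^2}\big(|q'-q|^2-\rho^2\big)
\]
has $H\varphi=F(x)\rho^{-2}\,\mathrm{Id}$, and it vanishes on the boundary of that ball. By (Q3), $u(q)\leq\varphi(q)$, which is \eqref{drop}.

\medskip
\noindent\textbf{Step 2: The potential dominates the maximal function.} Let
\[
\Omega=\{q\colon|x|\leq1,\ |a|\leq1,\ |\omega|\leq\rho/2\}.
\]
Fix $q\in\Omega$ and a unit vector $e\in\RR^n$, and let $\ell=x+\RR e$. Lemma \ref{harnackLem} applies to $U(\xi)=-u(q+e\xi)$. For $\xi\in S$, \eqref{drop} gives $U(\xi)\geq F(x+\xi_0e)/8$. Since $f$ is supported in the unit ball,
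\[
\rho^{1-n}\int_{\ell^\rho}f\leq\int_{-3}^3F(x+\xi_0e)\,d\xi_0\lesssim\log(1/\rho)\,(-u(q)).
\]
Hence $\mathcal N_\rho f(x)\lesssim\log(1/\rho)(-u(q))$ for all $q\in\Omega$.

\medskip
\noindent\textbf{Step 3: The size of the potential.} Let
\[
\psi(q)=\sum_{i=1}^n\log\frac{\rho^2+b_i^2+c_i^2}{401}.
\]
On $\cB$ we have $\psi\leq0$ and $|\psi|\lesssim\log(1/\rho)$. The matrix $H\psi$ is diagonal, with entries $4\rho^2(\rho^2+b_i^2+c_i^2)^{-2}$. So $\psi$ is psh, and $\det H\psi\gtrsim\rho^{-2n}$ on $\Omega$. By Step 2 and Lemma \ref{blockiLem},
\[
\int_{B(0,1)}(\mathcal N_\rho f)^n\lesssim(\log1/\rho)^n\int_\Omega(-u)^n\det H\psi\lesssim(\log1/\rho)^{2n}\int_\cB G\lesssim(\log1/\rho)^{2n}.
\]
This proves the proposition.\qed

\section{From lines to curves}\label{curveSec}
Fix $B\geq1$ and integers $\sigma_1,\dots,\sigma_J\geq0$, and suppose that $N=\sum\sigma_j\geq1$. For $g\colon\RR\times\RR^J\to\CC$ and $v\in[-B,B]^J$, define
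\[
K_\delta g(v)=\sup_\gamma\int_{-B}^BA_\delta g(t,\gamma(t))\,dt.
\]
The supremum is over polynomial curves with coefficients in $[-B,B]$ such that $\gamma_j(t)$ equals $v_jt^{\sigma_j}$ plus terms of lower degree.

\begin{prop}\label{curveProp}
For $q\geq N+1$, we have $\|K_\delta g\|_q\lesssim(\log1/\delta)^2\|g\|_q$.
\end{prop}
\begin{proof}
By H\"older's inequality it suffices to take $q=N+1$.

\medskip
\noindent\textbf{Step 1: All $\sigma_j=1$.} We use the rescaling from \cite{Tao}. We may assume that $g$ is supported in a ball of radius $O(1)$. Let $T\in[1/\delta,2/\delta]$ and $x,v\in[-B,B]^N$. For $|t|\leq B$, the line through $(0,x)$ and $(T,Tv)$ stays within $O(\delta)$ of $(t,x+tv)$. Put $L=C/\delta$ with $C$ large, and $f(z)=g(Lz)$. For a suitable $\rho\sim\delta^2$, it follows that
\[
K_\delta g(v)\lesssim L\,\mathcal N_\rho f\big((T,Tv)/L\big).
\]
The map $(T/L,v)\mapsto(T,Tv)/L$ is injective, has Jacobian comparable to $1$, and takes values in the unit ball. Proposition \ref{nikodymProp} in $\RR^{N+1}$ therefore gives
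\[
\|K_\delta g\|_{N+1}\lesssim L(\log1/\delta)^2\|f\|_{N+1}=(\log1/\delta)^2\|g\|_{N+1}.
\]

\medskip
\noindent\textbf{Step 2: All $\sigma_j\geq1$.} Index the coordinates of $z\in\RR^N$ by pairs $(j,i)$ with $0\leq i<\sigma_j$, and define $\pi_t\colon\RR^N\to\RR^J$ by $(\pi_tz)_j=\sum_it^iz_{j,i}$. Let $\tilde g(t,z)=g(t,\pi_tz)$ on a ball of large constant radius, and $\tilde g=0$ elsewhere. Integrating first in the variables $z_{j,0}$, we find that
\[
\|\tilde g\|_q\lesssim\|g\|_q,\qquad A_\delta g(t,\pi_tz)\lesssim A_{C\delta}\tilde g(t,z),
\]
the latter on the concentric ball of half the radius.

Suppose that $\gamma_j(t)=v_jt^{\sigma_j}+\sum_{i<\sigma_j}w_{j,i}t^i$. Set $u_{j,0}=0$ and $u_{j,\sigma_j}=v_j$, and choose $u_{j,i}\in[0,1]$ arbitrarily for $0<i<\sigma_j$. The line
\[
z_{j,i}(t)=w_{j,i}-u_{j,i}+t\,u_{j,i+1}
\]
satisfies $\pi_tz(t)=\gamma(t)$, because the extra terms telescope. Hence $K_\delta g(v)$ is dominated by the maximal function from Step 1, applied to $\tilde g$ and evaluated at the direction $(u_{j,i+1})_{j,i}$. Raise this inequality to the power $N+1$, and integrate over $v$ and the free variables $u_{j,i}$.

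\medskip
\noindent\textbf{Step 3: The general case.} If $\sigma_j=0$, then $\gamma_j$ is the constant $v_j$. Average $|g|$ at scale $\delta$ in these coordinates, freeze them, and apply Step 2 in the remaining ones. Fubini's theorem and Young's inequality finish the proof.
\end{proof}

Now divide the coordinates of $\RR^J$ into $d$ blocks, and let $N_i\geq1$ be the sum of the $\sigma_j$ in the $i$-th block.

\begin{prop}\label{mixedProp}
If $1\leq q_0\leq q_1\leq\dots\leq q_d\leq\infty$ and $1/q_0+\sum_{i=1}^dN_i/q_i=1$, then
\[
\|K_\delta g\|_{L^{q_1}\cdots L^{q_d}}\lesssim(\log1/\delta)^2\|g\|_{L^{q_0}_tL^{q_1}\cdots L^{q_d}}.
\]
\end{prop}
\begin{proof}
The admissible points $(1/q_0,\dots,1/q_d)$ form a simplex. Its vertices, indexed by $0\leq l\leq d$, are given by
\[
q_0=\dots=q_l=1+N_1+\dots+N_l,\qquad q_{l+1}=\dots=q_d=\infty.
\]
For $l=0$ the estimate is trivial. For $l\geq1$, take the essential supremum of $|g|$ over the last $d-l$ blocks, and apply Proposition \ref{curveProp} in the first $l$ blocks. Then interpolate.
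\end{proof}

\section{An $L^p$ improving estimate for slices}\label{sliceSec}
\subsection{Vandermonde determinants}
For integers $r,\sigma\geq0$, put
\[
D(r,\sigma)=\binom{r+\sigma}r,\qquad E(r,\sigma)=\binom{r+\sigma}{r+1}=\frac\sigma{r+1}D(r,\sigma).
\]
We abbreviate these to $D$ and $E$. There are $D$ monomials of degree at most $\sigma$ on $\RR^r$. For $t_1,\dots,t_D\in\RR^r$, let $V(t_1,\dots,t_D)$ be the ordinary determinant of the matrix $(t_i^\beta)$, where $|\beta|\leq\sigma$.

For a probability density $g$, write $h(g)=-\int g\log g$. We give $\RR^0$ the counting measure. The logarithmic Hardy--Littlewood--Sobolev inequality \cite{CL} says that every bounded, compactly supported probability density $\mu$ on $\RR$ satisfies
\begin{equation}\label{logHLS}
\iint\log|x-x'|\,\mu(x)\mu(x')\,dx\,dx'\geq h(\mu)-C,
\end{equation}
where $C$ is an absolute constant.

\begin{lem}\label{entropyLem}
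Let $g$ be a bounded Borel probability density on $[-1,1]^r$. Let $\varphi$ be a real Borel function on $\{g>0\}$ with $\int|\varphi|g<\infty$. Then
\[
\sup_{t_1,\dots,t_D\in\{g>0\}}\Big(\log|V(t_1,\dots,t_D)|+\sum_{i=1}^D\varphi(t_i)\Big)\geq E\,h(g)+D\int\varphi g-C_{r,\sigma}.
\]
\end{lem}
\begin{proof}
We induct on $r$; the case $r=0$ is trivial. Write $t=(t',x)$. Let $\mu$ be the marginal density of $x$, and let $g_x$ be the conditional density of $t'$. Put $D_j=D(r-1,\sigma-j)$ and $E_j=E(r-1,\sigma-j)$. Summing binomial coefficients gives
\begin{equation}\label{binomial}
\sum_{j=0}^\sigma D_j=D,\qquad\sum_{j=0}^\sigma jD_j=\sum_{j=0}^\sigma E_j=E.
\end{equation}

Choose $x_0,\dots,x_\sigma$, and place $D_j$ of the points on the hyperplane $x=x_j$. The polynomials
\[
(t')^\beta\prod_{i<j}(x-x_i),\qquad 0\leq j\leq\sigma,\quad|\beta|\leq\sigma-j,
\]
are obtained from the monomials by a unitriangular change of basis. In this basis the matrix defining $V$ is block triangular. Thus
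\[
|V|=\prod_{j=0}^\sigma\Big(|V_j|\prod_{i<j}|x_j-x_i|^{D_j}\Big),
\]
where $V_j$ is the determinant of degree $\sigma-j$ formed from the points on the $j$-th hyperplane.

Apply the induction hypothesis on each hyperplane. For almost every $(x_0,\dots,x_\sigma)$ with respect to $\mu^{\otimes(\sigma+1)}$, the supremum in the lemma is at least
\[
\sum_{j=0}^\sigma\Big(E_jh(g_{x_j})+D_j\int\varphi(t',x_j)g_{x_j}(t')\,dt'+D_j\sum_{i<j}\log|x_j-x_i|\Big)-C.
\]
Average this expression with respect to $\mu^{\otimes(\sigma+1)}$. The result follows from \eqref{logHLS}, \eqref{binomial}, and the identity $h(g)=h(\mu)+\int h(g_x)\mu(x)\,dx$.
\end{proof}

\begin{lem}\label{nonconcLem}
Let $\kappa=\sigma/(r+1)$. Every Borel function $g\geq0$ on $[-1,1]^r$ satisfies
\[
\int|V(t_1,\dots,t_D)|\prod_{i=1}^Dg(t_i)^{1+\kappa}\,dt_1\cdots dt_D\gtrsim\Big(\int g\Big)^{(1+\kappa)D}.
\]
\end{lem}
\begin{proof}
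By truncation and homogeneity, we may assume that $g$ is a bounded probability density. Give the polynomials of degree at most $\sigma$ the norm $\|Q\|=\int|Q|g^{1+\kappa}$. Take an Auerbach basis $Q_1,\dots,Q_D$, so that $\|Q_j\|=1$ and $|Q|\leq\|Q\|\sum_j|Q_j|$ pointwise for every $Q$. By Markov's inequality, the set
\[
Y=\Big\{t\colon g(t)^\kappa\sum_j|Q_j(t)|\leq2D\Big\}
\]
satisfies $\int_Yg\geq1/2$. On $Y$ we have $g^\kappa|Q|\leq2D\|Q\|$. Using this in each of the $D$ variables in turn gives
\[
\sup_{Y^D}\ |V|\prod_ig(t_i)^\kappa\leq(2D)^D\int|V|\prod_ig(t_i)^{1+\kappa}.
\]
Now apply Lemma \ref{entropyLem} to the density $\tilde g=g\chi_Y/\int_Yg\leq2g$, with $\varphi=\kappa\log\tilde g$. Since $E=\kappa D$, the two entropy terms cancel. So the supremum on the left is $\gtrsim1$.
\end{proof}

\subsection{Integration over polynomial graphs}
We now take $r=k-1$ and $D_i=D(k-1,s_i)$. Identify $\RR^{D_i}$ with the space of polynomials of degree at most $s_i$ on $\RR^{k-1}$. For $f\colon\RR^{k-1}\times\RR^d\to\CC$, define
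\[
Rf(Q_1,\dots,Q_d)=\int_{[-1,1]^{k-1}}f\big(t,Q_1(t),\dots,Q_d(t)\big)\,dt,\qquad Q_i\in\RR^{D_i}.
\]

\begin{prop}\label{sliceProp}
With $p=p_c$, we have $\|Rf\|_{L^{pD_1}\cdots L^{pD_d}}\lesssim\|f\|_p$.
\end{prop}

In degree one this is the $k$-plane transform estimate of Drury \cite{Dru} and Christ \cite{Chr}. The change of variables below follows their method; see Gressman \cite{Gre} for a general theory connecting such estimates with inequalities like Lemma \ref{nonconcLem}.

\begin{proof}
We may assume that $f\geq0$. First consider a single coordinate, of degree $\sigma\geq1$, and put $b_0=1+\sigma/k$. For fixed $t_1,\dots,t_D$, the linear map $Q\mapsto(Q(t_i))_i$ has determinant $V$. Hence, by Lemma \ref{nonconcLem},
\[
\|f\|_{b_0}^{b_0D}\geq\int_{\RR^D}\int|V|\prod_{i=1}^Df(t_i,Q(t_i))^{b_0}\,dt_1\cdots dt_D\,dQ\gtrsim\int(Rf)^{b_0D}.
\]
This proves the proposition for $d=1$. Interpolation with the trivial bound $L^1_tL^\infty_y\to L^\infty$ gives
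\begin{equation}\label{scalarMixed}
\|Rf\|_{bD}\lesssim\|f\|_{L^a_tL^b_y},\qquad b\geq b_0,\quad\frac1a+\frac\sigma{kb}=1.
\end{equation}

For $d\geq2$ we use induction. Let $p_*=p-s_d/k$ and $a=p/p_*$, so that $1/a+s_d/(kp)=1$. Define
\[
F(t,y_1,\dots,y_{d-1})=\|f(t,y_1,\dots,y_{d-1},\cdot)\|_p^a.
\]
Freeze $Q_1,\dots,Q_{d-1}$, and apply \eqref{scalarMixed} in the last coordinate with $b=p$. This yields
\[
\|Rf(Q_1,\dots,Q_{d-1},\cdot)\|_{pD_d}^a\lesssim RF(Q_1,\dots,Q_{d-1}).
\]
By the induction hypothesis, the $L^{p_*D_1}\cdots L^{p_*D_{d-1}}$ norm of the right side is $\lesssim\|F\|_{p_*}=\|f\|_p^a$. Taking $a$-th roots completes the proof.
\end{proof}

\section{Proof of Theorems \ref{kakeyaThm} and \ref{pqThm}}\label{mainSec}
We first note that increasing the numbers $m_i$ preserves any $L^p\to L^p$ bound for $M$ or $M_\delta$. Indeed, let $v'$ be the sum of the additional terms. The substitution
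\begin{equation}\label{shear}
f(t,y)\longmapsto f(t,y+v'(t))
\end{equation}
preserves $L^p$ norms and commutes with $A_\delta$. So we may apply the bound for each fixed $v'$, and then integrate in $v'$.

\begin{proof}[Proof of Theorem \ref{kakeyaThm}]
By the above, we may assume that $m_i=s_i+1$ for all $i$. By H\"older's inequality we may take $p=p_c$. Order the coordinates so that $s_1\leq\dots\leq s_d$; then $1\leq D_1\leq\dots\leq D_d$.

Write $t=(t',\tau)\in\RR^{k-1}\times\RR$, and expand $P=v+w$ as
\[
P_i(t',\tau)=\sum_{|\beta|\leq s_i}\gamma_{i,\beta}(\tau)\,(t')^\beta.
\]
The polynomial $\gamma_{i,\beta}$ has degree at most $s_i-|\beta|$, and its coefficient in that degree is the coefficient of $(t')^\beta\tau^{s_i-|\beta|}$ in $v_i$. Thus $\gamma=(\gamma_{i,\beta})$ is a curve of the kind considered in Section \ref{curveSec}, and its vector of leading coefficients is exactly $v$. The degrees in the $i$-th block sum to
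\[
N_i=\sum_{|\beta|\leq s_i}(s_i-|\beta|)=\frac{s_iD_i}k,
\]
because the $D_i$ monomials of degree $s_i$ are symmetric in the $k$ variables.

Let $g(\tau,\cdot)$ be the result of applying $R$ to the function $(t',y)\mapsto A_{C\delta}f(t',\tau,y)$. Changing each coefficient of a slice by at most $\delta$ moves its graph by $O(\delta)$. So if $C$ is large enough, then
\[
\int_{[-1,1]^{k-1}}A_\delta f\big(t',\tau,P(t',\tau)\big)\,dt'\lesssim A_\delta g(\tau,\gamma(\tau)).
\]
It follows that $M_\delta f\lesssim K_\delta g$. By \eqref{numerology}, Proposition \ref{mixedProp} applies with $q_0=p$ and $q_i=pD_i$. Using Proposition \ref{sliceProp} for each $\tau$, we conclude that
\begin{equation}\label{mixedMain}
\|M_\delta f\|_{L^{pD_1}\cdots L^{pD_d}}\lesssim(\log1/\delta)^2\|g\|_{L^p_\tau L^{pD_1}\cdots L^{pD_d}}\lesssim(\log1/\delta)^2\|f\|_p.
\end{equation}
Since $\cV$ is bounded and $D_i\geq1$, this implies \eqref{kakeyaBd}.
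\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{pqThm}]
The norm of $M_\delta$ is $O(1)$ from $L^\infty$ to $L^\infty$, and $O(\delta^{-d})$ from $L^1$ to $L^\infty$. By \eqref{mixedMain}, it is $O((\log1/\delta)^2)$ from $L^{p_c}$ to $L^{p_cD}$. Interpolation gives the exponent $d(1/p-D/q)$ on the triangle in the $(1/p,1/q)$ plane with these three vertices. On the two upper edges of the triangle, this exponent equals $0$ and $\frac k\sigma(p_c/p-1)$, respectively. Above the triangle, we use H\"older's inequality on $\cV$.
\end{proof}

\section{From Theorem \ref{kakeyaThm} to Theorem \ref{bourgainThm}}\label{bourgainSec}
Here we prove \eqref{bourgainBd} for non-exceptional families and $p>p_c$. By \eqref{shear}, there are only two cases to consider:
\begin{itemize}
\item[(a)] $k\geq2$, and $m_i=s_i+1$ for all $i$;
\item[(b)] $k=1$, and $m_i=s_i+2$ for all $i$.
\end{itemize}
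Throughout this section, $P=v+w$, $\partial_1=\partial/\partial t_1$, and $p_1=2s+1$.

\subsection{A maximal estimate for tangent lines}
\begin{lem}\label{jetLem}
For $g\colon\RR^k\times\RR^{2d}\to\CC$, we have
\[
\Big\|\sup_{w\in\cW}\int_{[-2,2]^k}A_\delta g\big(t,P(t),\partial_1P(t)\big)\,dt\Big\|_{L^{p_1}(\cV)}\lesssim(\log1/\delta)^2\|g\|_{p_1}.
\]
\end{lem}
\begin{proof}
In case (a), freeze $t_1,\dots,t_{k-1}$. As polynomials in $t_k$, the functions $P_i$ and $\partial_1P_i$ have degrees at most $s_i$ and $s_i-1$. Their coefficients in those degrees are the coefficients of $t_k^{s_i}$ and $t_1t_k^{s_i-1}$ in $v_i$. These are $2d$ distinct coordinates of $v$. Apply Proposition \ref{curveProp} with $N=2s-d$, and then use Minkowski's and H\"older's inequalities in the frozen variables.

In case (b), the polynomials
\[
(s_i+1)P_i-tP_i'\qquad\text{and}\qquad P_i'/(s_i+1)
\]
have degree at most $s_i$. Their coefficients in that degree are the two coefficients of $v_i$. They are obtained from $(P_i,P_i')$ by a $t$-dependent linear map with determinant $1$ and bounded entries. After this change of variables, Proposition \ref{curveProp} applies with $N=2s$ and thickness $C\delta$.
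\end{proof}

\subsection{High frequency decay}
Choose $\phi\in C_c^\infty((-1/2,1/2)^d)$ with $\int\phi=1$, and let $\psi=\phi-2^{-d}\phi(\cdot/2)$. Let $\Delta_\delta$ denote convolution in the variable $y$ with $\delta^{-d}\psi(\cdot/\delta)$.

\begin{prop}\label{decayProp}
There is a $c>0$ so that $\|M(\Delta_\delta f)\|_{p_1}\lesssim\delta^c\|f\|_{p_1}$.
\end{prop}
\begin{proof}
We may assume that $f$ vanishes for $t\notin I$. Let $r=\delta^{2/3}$, and let $e$ be the first coordinate vector of $\RR^k$. Define
\[
g(t,y,z)=\frac1r\int_0^r\Delta_\delta f(t+\theta e,\,y+\theta z)\,d\theta
\]
for $z$ in a ball $Z\subset\RR^d$ of large constant radius, and $g=0$ for $z\notin Z$.

\medskip
\noindent\textbf{Step 1: Velocity averaging.} Let $(\xi,\eta)$ be the frequency variables dual to $(t,y)$. For fixed $z$, the map $f\mapsto g$ is a Fourier multiplier of size
\[
O\big(|\hat\psi(\delta\eta)|\,(1+r|\xi_1+\eta\cdot z|)^{-1}\big).
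\]
We have $\int_Z(1+r|\xi_1+\eta\cdot z|)^{-2}dz\lesssim(r|\eta|)^{-1}$. Since $\int\psi=0$, we also have $|\hat\psi(\delta\eta)|^2\lesssim\delta|\eta|$. By Plancherel's theorem, $\|g\|_2^2\lesssim(\delta/r)\|f\|_2^2$. Interpolation with $\|g\|_\infty\lesssim\|f\|_\infty$ gives
\begin{equation}\label{averaging}
\|g\|_{p_1}\lesssim\delta^{1/(3p_1)}\|f\|_{p_1}.
\end{equation}

\medskip
\noindent\textbf{Step 2: Passing to tangent lines.} By Fubini's theorem,
\begin{equation}\label{fubini}
\int_I\Delta_\delta f(t,P(t))\,dt=\int_{[-2,2]^k}\frac1r\int_0^r\Delta_\delta f\big(t+\theta e,P(t+\theta e)\big)\,d\theta\,dt.
\end{equation}
Let $(y,z)$ lie within $O(\delta^2)$ of $(P(t),\partial_1P(t))$. For $0\leq\theta\leq r$, Taylor's theorem gives
\[
|P(t+\theta e)-y-\theta z|\lesssim r^2=\delta^{4/3}.
\]
Moreover, whenever $|y'-y''|\lesssim\delta^{4/3}$, we have
\[
|\Delta_\delta f(t,y')-\Delta_\delta f(t,y'')|\lesssim\delta^{1/3}A_{2\delta}f(t,y').
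\]
So the inner average in \eqref{fubini} differs from $g(t,y,z)$ by
\[
O\Big(\frac{\delta^{1/3}}r\int_0^rA_{2\delta}f\big(t+\theta e,P(t+\theta e)\big)\,d\theta\Big).
\]
Averaging over $(y,z)$ and integrating in $t$, we obtain
\[
\Big|\int_I\Delta_\delta f(t,P(t))\,dt\Big|\lesssim\int_{[-2,2]^k}A_{\delta^2}g\big(t,P(t),\partial_1P(t)\big)\,dt+\delta^{1/3}M_{2\delta}f(v).
\]
Take the supremum over $w$, and then the $L^{p_1}$ norm in $v$. Lemma \ref{jetLem} and \eqref{averaging} bound the first term, and Theorem \ref{kakeyaThm} bounds the second. The proposition follows with $c=1/(4p_1)$.
\end{proof}

\subsection{Summing over frequencies}
Since $|\Delta_\delta f|\lesssim A_\delta f$, Theorem \ref{kakeyaThm} shows that $M\Delta_\delta$ has norm $O((\log1/\delta)^2)$ on $L^{p_c}$. It has norm $O(1)$ on $L^\infty$. Interpolating with Proposition \ref{decayProp}, we find that its norm on $L^p$ is $O(\delta^{c_p})$, with $c_p>0$, for every $p_c<p<\infty$.

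For $f\in C_c(\RR^n)$, the expansion
\[
f=f*_y\phi+\sum_{j\geq1}\Delta_{2^{-j}}f
\]
converges uniformly. By H\"older's inequality, $\|M(f*_y\phi)\|_\infty\lesssim\|f\|_p$. Summing the geometric series proves \eqref{bourgainBd}.\qed

\section{From maximal functions to Theorem \ref{gmtThm}}\label{gmtSec}
Dilations in $t$ and in $y$ preserve the decomposition $P=v+w$. After a countable exhaustion and such a dilation, we may assume that $M\chi_E>0$ on a subset of $\cV$ with positive outer measure. Fix $p\in(p_c,\infty)$.

Suppose that $E$ has Hausdorff dimension less than $n-c$, where $c>0$. Given $j_0$, cover $E$ by dyadic cubes of sides $2^{-j}$, $j\geq j_0$, using at most $2^{j(n-c)}$ cubes of each size. Let $E_j$ be the union of the triples of the cubes of side $2^{-j}$. Then
\[
M\chi_E\leq\sum_{j\geq j_0}M_{2^{-j}}\chi_{E_j}.
\]
By Theorem \ref{kakeyaThm}, the right side has $L^p$ norm $O(\sum_{j\geq j_0}j^22^{-cj/p})$. This tends to $0$ as $j_0\to\infty$, so $M\chi_E=0$ almost everywhere, a contradiction.

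Now suppose that the family is not exceptional. By Theorem \ref{bourgainThm} and monotone convergence, $\|M\chi_U\|_p\lesssim|U|^{1/p}$ for every open set $U$. If $|E|=0$, then $E$ lies in open sets of arbitrarily small measure, and we reach the same contradiction.\qed

\appendix
\section{Examples}\label{exampleSec}
In the first three examples we take $w=0$.

\medskip
\noindent\textbf{The Knapp example.} For $0<r<1$, let $B_r=[r/2,r]^k\times[-Cr^{s_1},Cr^{s_1}]\times\dots\times[-Cr^{s_d},Cr^{s_d}]$. If $C$ is large, then the graph of every $v\in\cV$ over $[r/2,r]^k$ lies in $B_r$. Hence
\[
M\chi_{B_r}\gtrsim r^k,\qquad\|\chi_{B_r}\|_p\sim r^{kp_c/p}.
\]
The same lower bound holds for $M_\delta\chi_{B_r}$ when $r=\delta^{1/\max s_i}$. So for $p<p_c$, the operator $M$ is unbounded and the norm of $M_\delta$ grows like a power of $1/\delta$. This example also gives the second term in the exponent $\alpha$ of Theorem \ref{pqThm}.

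\medskip
\noindent\textbf{The other terms in Theorem \ref{pqThm}.} The characteristic function of a large ball gives the first term. Let $f$ be the characteristic function of $I\times[-C\delta,C\delta]^d$. Then $M_\delta f(v)\gtrsim1$ for $|v|\leq\delta$, which is a set of measure $\sim\delta^{dD}$. This gives the third term.

\medskip
\noindent\textbf{The endpoint in Theorem \ref{bourgainThm}.} Let $f=\sum_{j=1}^J2^{jk}\chi_{B_{2^{-j}}}$. The boxes have disjoint interiors, so $\|f\|_{p_c}\sim J^{1/p_c}$, while $Mf\gtrsim J$ on $\cV$. Thus \eqref{bourgainBd} fails at $p=p_c$. Here and in the other examples, $f$ can be replaced by a continuous majorant of nearly the same norm.

\medskip
\noindent\textbf{Exceptional families.} Suppose that $k=1$ and $m_1=s_1+1$. By Besicovitch's construction, there is a compact null set $X\subset\RR^2$ that contains a segment $\{(\tau,a\tau+b_a)\colon0\leq\tau\leq1\}$, with $|b_a|\leq1$, for every $a$ in some interval contained in $[-1,1]$. The set
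\[
E=\{(t,y)\in[0,1]\times[-C,C]^d\colon(t^{s_1},y_1)\in X\}
\]
is compact and null. But $M\chi_E(v)\geq1$ whenever $v_1(t)=at^{s_1}$ with $a$ in that interval. So \eqref{bourgainBd} fails for every finite $p$.

\end{document}
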